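\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\mb}{\mathbb}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rb}{\bar\rho}
\newcommand{\vc}{\check{\mathbf V}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Hom}{Hom}
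\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Mod}{Mod}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The Emerton--Gee stack and $\GL_2(\Qp)$]{The Emerton--Gee stack and the $p$-adic local Langlands correspondence for $\GL_2(\Qp)$ at all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

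\begin{abstract}
For every prime $p$, we embed the derived category of smooth $p$-power torsion representations of $\GL_2(\Qp)$ fully faithfully into Ind-coherent sheaves on the stack of \'etale $(\varphi,\Gamma)$-modules of rank two. The representations need not be locally admissible, and the theorem holds both with and without a fixed central character.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper constructs the categorical $p$-adic local Langlands embedding for $G=\GL_2(\Qp)$ with no restriction on the prime, on the central character, or on admissibility.

\subsection{Results}

Let $\OO$ be the ring of integers of a finite extension of $\Qp$, let $\zeta:\Qp^\times\to\OO^\times$ be a continuous character, and let $\varepsilon$ be the cyclotomic character. For $p\ge5$, Johansson, Newton and Wang-Erickson \cite[Thm.~1.1.1]{JNW} embed the derived category of locally admissible representations of $G$ with central character $\zeta$ into Ind-coherent sheaves on the stack of Galois representations with determinant $\zeta\varepsilon$. That stack is a disjoint union over residual pseudorepresentations. The Emerton--Gee stack $\cX$ of \'etale $(\varphi,\Gamma)$-modules of rank two interpolates between them. Emerton, Gee and Hellmann conjecture \cite[\S6.1]{EGH} that the derived category of all smooth representations embeds into sheaves on $\cX$.

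Write $\Mod_G^{sm}(\OO)$ for the category of smooth representations of $G$ on torsion $\OO$-modules, and $\mc A$ for its subcategory of finitely generated objects. A subscript $\zeta$ imposes the central character $\zeta$. Let $\cX_\zeta\subset\cX$ be the closed substack where the determinant character is $\zeta\varepsilon$. Put $K=\GL_2(\Zp)$, and let $Z$ be the centre of $G$.

\begin{theorem}\label{main}
Let $p$ be any prime and let $\zeta$ be arbitrary. There are exact, $\OO$-linear, fully faithful functors
\[
\mf A:D^b(\mc A)\to D^b_{coh}(\cX),\qquad \mf A_\zeta:D^b(\mc A_\zeta)\to D^b_{coh}(\cX_\zeta).
\]
They have cohomological amplitude in $[-1,0]$, and they send compact inductions of finite representations of $K$ or $KZ$ to sheaves in degree $0$.
\end{theorem}

\begin{corollary}\label{cor}
For every $p$ there are exact fully faithful embeddings
\[
D(\Mod_G^{sm}(\OO))\to\IndCoh(\cX),\qquad D(\Mod^{sm}_{G,\zeta}(\OO))\to\IndCoh(\cX_\zeta).
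\]
\end{corollary}

The statement of \cite[Thm.~1.1.1]{JNW} is the locally admissible part of this result; see Remark \ref{recover}.

\subsection{The proof}

The kernel of $\mf A$ is the smallest open $G$-stable submodule of Colmez's $D\boxtimes\mathbf P^1$, formed in families. We study it first near a closed point of $\cX$, where it is described by a coherent sheaf $\cT$ with an action of the algebra $\Lambda$ of a block.

For $p\le3$ the algebra $\Lambda$ can have infinite global dimension, and we do not compute it. Instead we describe $\cT$ in the same way for every reducible block. It is made from the universal bundle $\cV$ and the kernel $\cW$ of a map from $\cV$ to an Eisenstein sheaf. Estimates on weights along the reducible locus show that $\cT$ has no higher self-extensions, and that it has flat dimension at most one over its endomorphism ring. Ordinary parts then identify that ring with $\Lambda^{op}$. Letting the determinant vary is useful here: for $p=2$ it makes the stack the zero locus of a section of a vector bundle whose cohomology we can control.

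These results show that $\mf A$ preserves $\Ext$ groups into representations of finite length. We pass to compact inductions using finite generation over a localized Hecke algebra, and a grading by unramified twists.

\subsection{Relation to other work}

The closest result is that of Dotto, Emerton and Gee \cite{DEG}, who construct a fully faithful functor on $D^b(\mc A_\zeta)$ for $p\ge5$. Dowd \cite{Dowd} extends the locally admissible theorem of \cite{JNW} to $p=3$, and leaves the extension of \cite{DEG} to $p=3$ as an open problem. What is new in Theorem \ref{main} is the embedding of all smooth representations for $p=2$ and $p=3$, and the version without central character for every $p$. The proof does not use the main theorems of these three papers.

We do use several of their ideas. The Morita-theoretic treatment of a block and the use of good filtrations come from \cite{JNW}. Taking Colmez's construction in families as the kernel, and combining information at closed points with information on a dense open set, come from \cite{DEG}. Defining $\cT$ as a torsion-free quotient follows \cite[\S3.6]{DEG} and \cite{Dowd}; Dowd also identifies endomorphism rings by a depth argument. Our resolution of the universal principal series is modelled on \cite[(234), (235)]{Pas}. Eisenstein sheaves appear in this setting in \cite[\S7.5]{EGH}, and the weight estimates are in the style of the window theorems of Halpern-Leistner \cite{HL}. For $p\ge5$ and fixed central character, Lemma \ref{repAR} is essentially contained in \cite{DEGloc,Pas}. Our main arithmetic inputs are the theorems of Pa\v sk\=unas--Tung \cite{PT} and B\"ockle--Iyengar--Pa\v sk\=unas \cite{BIP}.

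The conjecture of \cite{EGH} also predicts further compatibilities, for example with duality. We do not prove these, and we do not compare $\mf A_\zeta$ with the functor of \cite{DEG}.

\subsection{Outline of the paper}

Section \ref{s2} describes $\cX$ and its completions. Section \ref{s3} contains the calculations with coherent sheaves, and Section \ref{s4} the representation theory. Section \ref{s5} proves the main theorem.

\subsection*{Notation and conventions}

Let $\varpi$ be a uniformizer of $\OO$, let $k=\OO/\varpi$, and let $\omega=\varepsilon\bmod\varpi$. Write $\mc G$ for the absolute Galois group of $\Qp$ and $h^i$ for $\dim H^i(\mc G,-)$. Class field theory is normalized as in \cite{JNW}, and $\mathrm{ur}_u$ is the unramified character sending $p$ to $u$. Let $B$ and $\bar B$ be the upper and lower Borel subgroups of $G$, let $T=B\cap\bar B$, and put $z=\sm p00p$ and $w=\sm0110$.

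\emph{Finite} modules and representations are those of finite cardinality. Grading is cohomological. An object is \emph{built from} some given objects if it is obtained from them by finitely many extensions, without shifting. Our constructions commute with finite unramified extensions of $\OO$. We make such an extension whenever a residual representation or an eigenvalue requires one.

\section{Stacks of representations and their completions}\label{s2}

\subsection{Completion of abelian categories}

Let $\mc S$ be a Serre subcategory of an essentially small abelian category $\mc C$. We say that $\mc S$ has the \emph{Artin--Rees property} if, for each $X\in\mc C$, every subobject of $X$ lying in $\mc S$ injects into some quotient of $X$ lying in $\mc S$. An example is given by the coherent sheaves supported on a closed subset of a Noetherian stack. Let $X^\wedge\in\Pro\mc S$ be the system of quotients of $X$ that lie in $\mc S$.

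\begin{lemma}\label{AR}
If $\mc S$ has the Artin--Rees property, then $X\mapsto X^\wedge$ is exact, and
\[
\Hom_{D^b(\mc C)}(X,Y)\cong\Hom_{D^b(\Pro\mc S)}(X^\wedge,Y^\wedge)
\]
whenever $Y$ has cohomology in $\mc S$.
\end{lemma}

\begin{proof}
Completion is right exact. For left exactness, given $X''\subset X'\subset X$ with $X'/X''\in\mc S$, apply the hypothesis to $X'/X''\subset X/X''$. For $X\in\mc C$, the $\delta$-functors $\Ext^i(X,-)$ and $\Ext^i(X^\wedge,-)$ on $\mc S$ agree in degree $0$. A Yoneda class of positive degree with values in $Y$ is killed by some injection $Y\to Y'$. In both categories we may take $Y'\in\mc S$. So both $\delta$-functors are universal, and hence they agree. The general case follows by d\'evissage.
\end{proof}

\subsection{The Emerton--Gee stack}

If $p$ is nilpotent in $A$, a point of $\cX(A)$ is a projective \'etale $(\varphi,\Gamma)$-module of rank two over $A((X))$, where $\varphi(X)=(1+X)^p-1$ and $\Gamma=\Zp^\times$. We use the following results of \cite{EG}, which hold for every $p$.

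\begin{enumerate}
\item[(X1)] $\cX$ is a Noetherian formal algebraic stack with affine diagonal. If $\mc I$ is the ideal of $\cX_{red}$, then $\cX_n=V(\mc I^n)$ is an algebraic stack of finite type (\S5.5).
\item[(X2)] The closed points of $\cX$ are the semisimple residual representations, and each residual representation specializes to its semisimplification (Thm.~6.6.3).
\item[(X3)] The stack of continuous representations of $\mc G$ maps to $\cX$ by a monomorphism. This map is versal at finite type points, and is an equivalence on finite coefficient rings (\S3.6, Thm.~6.7.2).
\item[(X4)] The Herr complex is perfect in degrees $[0,2]$, commutes with finite type base change, and computes morphisms and extensions (\S5.1). A module of rank one is the tensor product of a line bundle and the module of a unique locally constant character of $\Qp^\times$ (\S7.2).
\item[(X5)] The lattices in crystalline representations of given Hodge--Tate weights lie in a closed substack whose reduction modulo $\varpi$ is algebraic of finite type (Thm.~4.8.12).
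\end{enumerate}

Put $\Coh(\cX)=\bigcup_n\Coh(\cX_n)$. Then $D^b_{coh}(\cX)=\varinjlim D^b_{coh}(\cX_n)=D^b(\Coh\cX)$, and $\IndCoh(\cX)$ is its Ind-completion. We write $\delta$ for $\varepsilon^{-1}$ times the determinant character.

For characters $\chi_1,\chi_2:\mc G\to k^\times$, let $\mc Y\to\mb G_{m,k}^2$ be the stack of extensions
\[
0\to\chi_1\mathrm{ur}_{u_1}\otimes\mc L_1\to D\to\chi_2\mathrm{ur}_{u_2}\otimes\mc L_2\to0
\]
of $(\varphi,\Gamma)$-modules, where the $\mc L_i$ are line bundles on the base.

\begin{lemma}\label{ext}
The stack $\mc Y$ is algebraic of finite type, and $\mc Y\to\cX\times\Gm^2$ is proper. Over the open set where $\chi_1\chi_2^{-1}\mathrm{ur}_{u_1/u_2}\ne1,\omega$, this map is a closed immersion, and $\mc Y$ is the quotient of a line bundle by $\Gm^2$ acting through a nontrivial character.
\end{lemma}

\begin{proof}
By (X4), $\mc Y$ is the quotient by $C^0\rtimes\Gm^2$ of the scheme of $1$-cocycles of a complex of vector bundles $C^0\to C^1\to C^2$. Over the stated open set this complex is quasi-isomorphic to a line bundle in degree $1$. There are also no maps between the two characters after any base change, so the submodule of $D$ is unique and our map is a monomorphism there.

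It remains to check the valuative criterion. Let $A$ be a discrete valuation ring over $k$ with fraction field $\kappa$, and let $D\in\cX(A)$. It is free, because $A((X))$ is a principal ideal domain. After twisting, the given submodule over $\kappa$ is spanned by a vector $v=\sum v_nX^n\in\kappa((X))^2$ fixed by $\varphi$ and $\Gamma$. For large $n$, the equation $v=\varphi(v)$ expresses $v_n$ as an $A$-linear function of the $v_m$ with $m<n$. So we can scale $v$ to lie in $D$ and have nonzero reduction.

Let $f\in A[[X]]$, with $f(0)\ne0$, generate the ideal of its coordinates. Since $D$ is \'etale, $f(X^p)$ generates the same ideal. Thus $f(X^p)/f(X)\in A[[X]]^\times$. Comparing the orders of vanishing of the reductions shows that $f$ is a unit. Hence $v$ spans a direct summand, which is the unique extension of the given submodule. The quotient has the required form by (X4).
\end{proof}

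\subsection{Algebraic models}\label{models}

Fix a semisimple $\rb:\mc G\to\GL_2(k)$. Let $C$ be the universal deformation ring of $\omega^{-1}\det\rb$. By \cite[Thms.~1.1, 1.2, Cor.~1.3]{BIP}, the framed deformation ring $R^\square_{\rb}$ is reduced, flat over $C$, and a complete intersection of relative dimension $8$ over $\OO$.

If $\rb$ is absolutely irreducible, let $R$ be its universal deformation ring and put $\fX=[\Spec R/\Gm]$.

Now let $\rb=\chi_1\oplus\chi_2$, and consider the completion of $\OO[[\mc G]]$ at the kernel of $\rb$. By the usual obstruction theory, it is the quotient of the completed path algebra over $\OO$ of a quiver by finitely many relations. The vertices are the distinct $\chi_i$. From $\chi_i$ to $\chi_j$ there are $h^1(\chi_j/\chi_i)$ arrows and $h^2(\chi_j/\chi_i)$ relations.

Let $\mb A$ be the affine space of representations of the quiver with the dimension vector of $\rb$. It carries an action of $H=\Gm^2$ if $\chi_1\ne\chi_2$, and of $H=\GL_2$ otherwise. Let $R$ be the completion of $\OO[\mb A]^H$ at the origin of the special fibre, and put
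\[
\wt\fX=[\Spec(\OO[\mb A]\otimes_{\OO[\mb A]^H}R)/H].
\]
This is a regular stack with one closed point. The endomorphism ring of its tautological bundle $\cV$ is finitely generated as an $R$-module, so the completed path algebra acts on $\cV$. The relations therefore define a section $\mathbf r$ of a vector bundle $\cN$ of rank $h^2(\mathrm{ad}\,\rb)$. Let $\fX$ be its zero locus.

In both cases let $\m$ be the maximal ideal of $R$, and put $\fX_j=V(\m^j)\subset\fX$. By construction, $\varinjlim\fX_j$ is the stack of continuous representations with residual semisimplification $\rb$, and $\cV$ is the universal one. The quoted results and the Euler characteristic formula show that $\mathbf r$ is a regular section and that $\fX$ is flat over $C$. Indeed, both assertions can be checked at the closed point.

Let $S$ be the completed local ring of a smooth chart of $\cX$ at a point over $\rb$. By (X3) it is also versal for $\fX$, so $\Spec S\to\fX$ is flat. We call pullback to $S$ the \emph{stalk at} $\rb$. Stalks at closed points detect exactness of coherent sheaves.

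\begin{lemma}\label{completion}
Each $\fX_j\to\cX$ is a closed immersion. If $\mc Z_{\rb}$ is its image, then coherent sheaves on $\cX$ supported on $\mc Z_{\rb}$ are the same as coherent sheaves on $\fX$ killed by a power of $\m$.
\end{lemma}

\begin{proof}
The map is a monomorphism by (X3). If $\rb$ is irreducible, $\fX_1$ is the residual gerbe of a closed point. Otherwise $\fX_1$ is covered by the fibres over $(1,1)$ of the stacks $\mc Y$ for $(\chi_1,\chi_2)$ and $(\chi_2,\chi_1)$, which are proper over $\cX$. In either case the map is universally closed, hence a closed immersion. Its ideal in $S$ is $\m^jS$. A coherent sheaf supported on $\mc Z_{\rb}$ is therefore killed by the ideal of some $\fX_j$ at the closed point, and so everywhere.
\end{proof}

\section{Coherent sheaves on stacks of Galois representations}\label{s3}

We keep the notation of \S\ref{models}.

\subsection{The universal bundle}

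\begin{lemma}\label{proj}
Let $\cF$ be a coherent sheaf on $\fX$.
\begin{enumerate}
\item $R\Gamma(\fX,\cF)$ is bounded, with finitely generated cohomology over $R$.
\item Let $\Lambda$ be either $C$ or a module-finite $R$-algebra acting on $\cF$, and suppose that $\cF$ has finite flat dimension over $\Lambda$. For a perfect complex $\mc P$ and a finitely generated $\Lambda$-module $N$,
\[
\RHom(\mc P,\cF)\otimes^L_\Lambda N\cong\RHom(\mc P,\cF\otimes^L_\Lambda N).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), only the case $H=\GL_2$ needs comment. Finite generation is \cite[Thm.~10.5]{vdK}. By Nakayama's lemma, boundedness can be checked after tensoring with the Koszul complex on generators of $\m$. This reduces us to coherent sheaves on $[\mb A_k/H]$. The algebra $k[\mb A]$ has a good filtration, so these have finite good filtration dimension by \cite{SvdK}, and hence bounded cohomology.

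For (2), there are finitely many simple $\Lambda$-modules. So there is a $b$ such that the right side lies in degrees $\le b$ for every finite $N$. The same Koszul argument extends this bound to every finitely generated $N$. The cone of the natural map is therefore bounded above uniformly in $N$, and it vanishes for free $N$. Replacing $N$ by its syzygies shows that the cone is zero.
\end{proof}

Put $E=\End_\fX(\cV)$. For $\zeta:C\to\OO$, let $E_\zeta$ be the maximal $\OO$-flat quotient of the universal Cayley--Hamilton algebra of $\rb$ with determinant $\zeta\varepsilon$.

\begin{proposition}\label{E}
We have $\Ext^i(\cV,\cV)=0$ for $i>0$. The ring $E$ is a $C$-flat quotient of $C[[\mc G]]$, and $E\otimes_{C,\zeta}\OO=E_\zeta$.
\end{proposition}

\begin{proof}
Vanishing and surjectivity are clear if $\rb$ is irreducible, so suppose first that it is reducible. We claim that
\[
H^i(\wt\fX,\cV\otimes\cV^*\otimes\wedge^j\cN^*)=0\qquad(i>0).
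\]
This is clear for $H=\Gm^2$. For $H=\GL_2$, each graded piece of $\OO[\mb A]$ is a finitely generated free $\OO$-module, so by flat base change and Nakayama's lemma we may work on $[\mb A_k/H]$. Modules with good filtration are acyclic and closed under tensor products \cite[II.4]{Jan}. So it suffices that the representation defining $\cV\otimes\wedge^j\cN^*$ has a good filtration. If $p>2$, then $\cN=0$. If $p=2$, then $\cN=\cV\otimes\cV^*$, and the $\SL_2$-weights of that representation lie in $\{\pm1,\pm3\}$. In characteristic $2$ the induced modules of highest weights $1$ and $3$ are simple. Thus any composition series is a good filtration, proving the claim.

The Koszul resolution of $\fX$ now gives the vanishing, and shows that $\End_{\wt\fX}(\cV)\to E$ is onto. The ring $\OO[\mb A]^H$ is generated by traces and determinants of paths, and $\End_{\wt\fX}(\cV)$ is spanned over $R$ by paths. This is elementary for $H=\Gm^2$. For $H=\GL_2$ it is Donkin's theorem \cite{Don}, applied also to invariants that are linear in one extra matrix. The image of $C[[\mc G]]$ in $E$ is closed and contains the paths. It contains the trace and determinant of each of its elements, because
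\[
\mathrm{tr}(g)=g+\det(g)g^{-1},\qquad \det(x+y)=\det x+\det y+\mathrm{tr}(x)\mathrm{tr}(y)-\mathrm{tr}(xy).
\]
So this image is $E$.

For any $\rb$, Lemma \ref{proj} shows that $E\otimes^L_Ck$ lies in degrees $\ge0$. Hence $E$ is flat over $C$. It follows that $E\otimes_C\OO$ is $\OO$-flat, and so is a quotient of $E_\zeta$. Finally, $E_\zeta$ acts faithfully on the universal framed deformation of determinant $\zeta\varepsilon$ \cite[Appendix]{PT}, and this action factors through $E\otimes_C\OO$.
\end{proof}

\subsection{The reducible locus}

For the rest of this section let $\rb=\chi_1\oplus\chi_2$. Let $q:\wt{\mb P}\to\wt\fX$ classify line subbundles $\mc L_1\subset\cV$ stable under the vertex idempotents, and let $\mb P$ be its restriction to $\fX$. If $\chi_1=\chi_2$, then $q$ is a $\mathbf P^1$-bundle, and we put $\nu=1$. Otherwise $\wt{\mb P}$ is two copies of $\wt\fX$, and we put $\nu=0$. Set
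\[
\mc L_2=\cV/\mc L_1,\qquad \cM=\mc L_1^{-1}\otimes\mc L_2,\qquad \ell_n=\mc L_2\otimes\cM^n.
\]
Thus $\ell_0=\mc L_2$, $\ell_{-1}=\mc L_1$ and $q_*\ell_0=\cV$.

On each component, number the characters so that $\mc L_i$ belongs to $\chi_i$. Put
\[
s=h^2(\chi_2/\chi_1),\quad s'=h^2(\chi_1/\chi_2),\quad a=h^1(\chi_2/\chi_1)=1+\nu+s,\quad d=2h^2(k).
\]
We have $s,s'\in\{0,1\}$. The arrows from $\chi_1$ to $\chi_2$ give a regular sequence $c_1,\dots,c_a$ of sections of $\cM$. Its zero locus $\wt{\mb B}$ is where $\mc L_1$ is stable under all arrows. Explicitly,
\[
\wt{\mb B}=[\Spec\wt\Theta[b_1,\dots,b_{1+\nu+s'}]/H_B].
\]
Here $H_B$ is the Borel subgroup of $H$, the ring $\wt\Theta$ is the power series ring over $\OO$ in the $4+d$ diagonal entries of the arrows, and the $b_i$ are the upper right entries.

Put $\mb B=\wt{\mb B}\cap\mb P$. Let $\mc J\subset\OO_{\mb P}$ be its ideal, and let $\cK$ be the Koszul complex of the $c_i$ on $\mb P$, in degrees $[-a,0]$. Let $\Theta$ be the deformation ring of the pair $(\chi_1,\chi_2)$, with universal characters $(\theta_1,\theta_2)$. When no component has been singled out, $\Theta$ means the product of these rings over the components.

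The section $\mathbf r|_{\wt{\mb B}}$ lies in the upper triangular subbundle $\cN_B\subset q^*\cN$. We have $q^*\cN/\cN_B=\cM^{\oplus s}$, and $\cN_B$ is an extension of $\OO^{\oplus d}$ by $(\cM^{-1})^{\oplus s'}$.

\begin{lemma}\label{borel}
\begin{enumerate}
\item If $s'=0$, then $\mb B=[\Spec\Theta[b]/H_B]$. If $s'=1$, then $\mb B$ is cut out in this stack by a nonzerodivisor $f=\sum f_ib_i$. The specialization of $f$ to a local field is nonzero unless $\theta_1/\theta_2$ specializes to $\varepsilon$.
\item There is a triangle $(\cM^{-1}|_{\mb B})^{\oplus s}[1]\to\cK\to\OO_{\mb B}$.
\item $R\Gamma(\wt{\mb B},\OO)=\wt\Theta$ and $R\Gamma(\mb B,\OO)=\Theta$. For $n>0$, the sheaf $\cM^n$ has no cohomology on either stack.
\end{enumerate}
\end{lemma}

\begin{proof}
The $d$ diagonal entries of $\mathbf r$ cut out $\Theta$, which is reduced of relative dimension $4$. So they form a regular sequence. If $s'=1$, there is one more entry $f$, which is linear in $b$ by its weight. Over a local field, its zeros are the extensions of $\theta_2$ by $\theta_1$ together with a linear splitting that respects the idempotents. They form a space of dimension
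\[
h^1(\theta_1/\theta_2)+\nu-h^0(\theta_1/\theta_2)=1+\nu+h^2(\theta_1/\theta_2).
\]
There are $2+\nu$ variables, so Tate duality gives (1).

The complex $\cK$ computes $\OO_{\wt{\mb B}}\otimes^L\OO_{\mb P}$. So does the Koszul complex of $\mathbf r$ on $\wt{\mb B}$. By (1), $\mathbf r$ is a regular section of $\cN_B$ there, which gives (2).

For (3), compute $H_B$-cohomology as the torus invariants of the cobar complex of the unipotent radical. The $b_i$ and the coordinate on the unipotent radical all have the weight of $\cM$. This proves (3) for $\wt\Theta[b]$ and $\Theta[b]$. If $s'=1$, use also the resolution $f:\cM\to\OO$ of $\OO_{\mb B}$.
\end{proof}

Define $\cE_n=Rq_*(\ell_n|_{\mb B})$, $\cE=\cE_0$ and $\cW=Rq_*(\mc J\otimes\ell_0)$. The right exact functor $R^1q_*$ kills $\ell_0$ and $\ell_{-1}$, and $\mc J\otimes\ell_0$ is a quotient of $\ell_{-1}^{\oplus a}$. So $\cE$ and $\cW$ are sheaves, and
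\begin{equation}\label{WVE}
0\to\cW\to\cV\to\cE\to0
\end{equation}
is exact. Removing the last term of $\cK\otimes\ell_0$, Lemma \ref{borel}(2) gives a sheaf $\mc H$ with exact sequences
\begin{equation}\label{H}
0\to\ell_{-a}\to\dots\to\ell_{-1}^{\oplus a}\to\mc H\to0,\qquad
0\to(\ell_{-1}|_{\mb B})^{\oplus s}\to\mc H\to\mc J\otimes\ell_0\to0.
\end{equation}
The action on $\mc L_2|_{\mb B}$ gives a map $E\to\Theta$. It is onto, because the values of $\theta_2$ and $\delta$ generate $\Theta$ topologically. Let $J$ be its kernel.

\begin{lemma}\label{W}
\begin{enumerate}
\item $\RHom(\cV,\cW)=J$ and $\cW=J\cV$.
\item $\cW$ is flat over $C$.
\item If $\Theta'$ is a power series ring over $k$ that is a quotient of $\Theta$, and $\theta_1/\theta_2$ is nonconstant over $\Theta'$, then $\cE\otimes^L_\Theta\Theta'$ is concentrated in degree $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bundle $\cV^*\otimes\ell_0$ is built from $\OO$ and $\cM$. So $\RHom(\cV,\cE)=\Theta$, and hence $\RHom(\cV,\cW)=J$. To finish (1), we show that $\cW$ is a quotient of a sum of copies of $\cV$. This is clear if $\nu=0$. If $\nu=1$, the second sequence in \eqref{H} shows that $q_*\mc H\to\cW$ is onto. The first shows that $q_*\mc H$ is a quotient of a sum of copies of $R^1q_*\ell_{-2}=\cV$.

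By Lemma \ref{borel}(1), $\OO_{\mb B}$ has flat dimension at most $1$ over $\Theta$, and $\OO_{\mb B}\otimes^L_\Theta\Theta'$ lies in degree $0$. The projection formula gives the same statements for $\cE$. This proves (3). It also proves (2), since $\Theta$ and $\cV$ are flat over $C$.
\end{proof}

\subsection{Ext groups and flat dimension}

Fix a component of $\mb P$; in what follows $\cE_n$ may be replaced by the corresponding summand. For $\cF\in D^b_{coh}(\fX)$ put
\[
Y_n(\cF)=\RHom(Rq_*(\cK\otimes\ell_n),\cF).
\]
The first argument is a perfect complex.

\begin{lemma}\label{Y}
If $Y_n(\cF)=0$ for all $n<0$, then $\RHom(\cE_n,\cF)=0$ for all $n<0$, and $\RHom(\cE,\cF)=Y_0(\cF)$.
\end{lemma}

\begin{proof}
For $n<0$, Lemma \ref{borel}(2) gives $\Ext^i(\cE_n,\cF)\cong\Ext^{i-2}(\cE_{n-1},\cF)^{\oplus s}$. These groups vanish for $i\ll0$, uniformly in $n$, so they all vanish. The same triangle for $n=0$ gives the last assertion.
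\end{proof}

\begin{proposition}\label{weights}
Let $\cF$ be $\cV$ or $\cW$. Then $Y_n(\cF)=0$ for $n<0$. The complex $\RHom(\cE,\cF)$ is concentrated in degree $1$, where it is a maximal Cohen--Macaulay $\Theta$-module. Moreover $\Ext^i(\cV\oplus\cW,\cV\oplus\cW)=0$ for $i>0$.
\end{proposition}

\begin{proof}
Regard $\cF$ as a sheaf on $\wt\fX$, and let $\cF_B$ be its derived pullback to the chosen component of $\wt{\mb B}$. The relative dualizing complex of $\wt{\mb B}\to\wt\fX$ is $\cM^{a-\nu}[\nu-a]$. So duality gives
\begin{equation}\label{dual}
Y_n(\cF)=\RHom_{\wt{\mb B}}(\ell_{n-1-s},\cF_B)[-1-s].
\end{equation}
We claim that $\cF_B$ is built from
\begin{equation}\label{claim}
\text{shifts of }\ell_m\text{ with }m>-1-s,\qquad\text{and}\qquad\ell_{-1-s}[s+i]\ \text{ with }0\le i\le d.
\end{equation}
For $\cV$, this follows from the resolution $\cV\otimes\wedge^\bullet\cN^*$. Indeed, $\cV$ is built from $\ell_0$ and $\ell_{-1}$, while $\cN^*$ is built from $s$ copies of $\cM^{-1}$, $d$ copies of $\OO$, and $s'$ copies of $\cM$.

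For $\cW$, note that the kernel of the surjection of Koszul complexes $\wedge^\bullet q^*\cN^*\to\wedge^\bullet\cN_B^*|_{\wt{\mb B}}$ resolves $\mc J$ on $\wt{\mb P}$. Its $j$th term is built from $(\cM^{-1})^{\oplus s}\otimes\wedge^{j-1}\cN_B^*$ and the tensor product of $\wedge^j\cN_B^*$ with the ideal of $\wt{\mb B}$. Resolve that ideal by the Koszul complex of the $c_i$. We find that $\mc J\otimes\ell_0$ is built from
\[
\ell_{v-u}[u-1+v+i]\qquad(1\le u\le a,\ 0\le v\le s',\ 0\le i\le d),
\]
together with shifts of $\ell_{v-1}$ if $s=1$. Thus it is built from shifts of $\ell_m$ with $-a<m<s'$, and the objects $\ell_{-a}[a-1+i]$. We now apply $Rq_*$ and pull back.
\begin{itemize}
\item If $\nu=1$, then $s'=s$. The pullback of $Rq_*\ell_m$ is $\cV$ for $m=0$ and is zero for $m=-1$. For $m\le-2$ it is built from $\ell_{m+1}[-1],\dots,\ell_{-2-m}[-1]$.
\item If $\nu=0$, then $\ell_m$ on the chosen component gives $\ell_m$. On the other component, where $s$ and $s'$ are interchanged, $\ell_m$ gives $\ell_{-1-m}$.
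\end{itemize}
In both cases \eqref{claim} follows.

By \eqref{dual}, \eqref{claim} and Lemma \ref{borel}(3), we have $Y_n(\cF)=0$ for $n<0$, and $Y_0(\cF)$ is built from the $\wt\Theta[i-1]$. So $Y_0(\cF)$ is represented by a complex of finitely generated free $\wt\Theta$-modules in degrees $[1-d,1]$. By Lemma \ref{Y} it computes $\RHom(\cE,\cF)$, so its cohomology is supported on $\Spec\Theta$, which has codimension $d$. By the acyclicity lemma, the cohomology lies in degree $1$ and is maximal Cohen--Macaulay over $\Theta$. The last assertion now follows from \eqref{WVE}, Proposition \ref{E} and Lemma \ref{W}(1).
\end{proof}

Call two sheaves \emph{additively equivalent} if each is a summand of a finite sum of copies of the other.

\begin{proposition}\label{flat}
If $\cT$ is additively equivalent to $\cV\oplus\cW$, then $\cT$ has flat dimension at most $1$ over $\End(\cT)$.
\end{proposition}

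\begin{proof}
Fix a component of $\mb P$, and put $h(-)=\RHom(Rq_*(-)[\nu],\cT)$. For $j\ge1$, let $\cK^{(j)}$ be the truncated Koszul complex with $\wedge^i(\OO^a)\otimes\ell_{i-j}$ in degree $i$, for $0\le i\le\min(a,j-1)$. We check that $h(\cK^{(j)})$ has Tor-amplitude in $[-1,0]$ over $\End(\cT)$.
\begin{itemize}
\item For $j>a$, the complex is $\cK\otimes\ell_{a-j}[-a]$, and $h$ vanishes on it by Proposition \ref{weights}.
\item For $j=a$, the complex is $\mc H[1-a]$. By \eqref{H} and Lemma \ref{Y}, $h(\cK^{(a)})$ is a summand of $\Hom(\cW,\cT)[s]$.
\item For $j<a$, the object $Rq_*\cK^{(j)}[\nu]$ is zero or a summand of $\cV$.
\end{itemize}

Next, $\ell_{-j}$ is built from the $\cK^{(j')}$ with $j'\le j$. To see this, regard $\mc U=\bigoplus_{j\ge1}\ell_{-j}^*$ as a graded module over $\OO[c_1,\dots,c_a]$. The part of $\mc U\otimes^L_{\OO[c]}\OO$ in degree $j$ is the dual of $\cK^{(j)}$. Filtering $\OO[c]$ by powers of $(c_1,\dots,c_a)$ gives a filtration of $\mc U$ that is finite in each degree, and dualizing proves the assertion.

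So $h(\ell_{-j})$ has Tor-amplitude in $[-1,0]$. As $j$ and the component vary, the $Rq_*\ell_{-j}[\nu]$ include the bundles of all Weyl modules of $H$ on which the scalars act with weight $1$. Weyl modules of any other scalar weight are orthogonal to $\cT$. Now $\OO[H]$ has an exhaustive filtration by duals of Weyl modules \cite[II.4.20, II.B]{Jan}. Hence $R\Gamma(\fX,\cT\otimes\OO[H])$ has Tor-amplitude in $[-1,0]$. This is the module of sections of $\cT$ on the affine cover of $\fX$.
\end{proof}

\section{Representation theory preliminaries}\label{s4}

\subsection{Finiteness and blocks}\label{blocks}

Let $\sigma$ be a Serre weight. We recall the following facts \cite{BL,Br,HV}. The representation $\ind_K^G\sigma$ is torsion-free over its endomorphism ring $k[t,z^{\pm1}]$. For any extension of $\sigma$ to $KZ$, the representation $\ind_{KZ}^G\sigma$ is torsion-free over $k[t]$, and its proper quotients have finite length. If $\dim\sigma>1$, then
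\begin{equation}\label{BL}
(\ind_K^G\sigma)[1/t]\cong\Ind_B^G(\ind_{T\cap K}^T\chi_\sigma)
\end{equation}
for a character $\chi_\sigma$ of $T\cap K$. If $\dim\sigma=1$, then $\ind\sigma$ embeds in $\ind(\sigma\otimes\mathrm{Sym}^{p-1}k^2)$, for induction from either group.

The irreducible admissible representations fall into blocks indexed by the semisimple $\rb$ \cite{PasB,PT}. If $\rb$ is irreducible, its block consists of one supersingular representation. The block of $\chi_1\oplus\chi_2$ consists of the constituents of $\Ind_B^G(\chi_1\otimes\chi_2\omega^{-1})$ and $\Ind_B^G(\chi_2\otimes\chi_1\omega^{-1})$. The blocks do not depend on whether the central character is fixed, since a nonsplit extension of distinct irreducibles has a central character.

\begin{lemma}\label{repAR}
Every object of $\mc A$ is Noetherian. The finite length representations in a block have the Artin--Rees property in $\mc A$, and likewise in $\mc A_\zeta$.
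\end{lemma}

\begin{proof}
Let $G^0=\ker|\det|$. The representation $\ind_K^{G^0}\sigma$ is Noetherian, because its induction from $G^0Z$ to $G$ is the Noetherian representation $\ind_{KZ}^G\sigma$. Since $G/G^0\cong\mb Z$, the leading term argument of Hilbert's basis theorem shows that $\ind_K^G\sigma$ is Noetherian. The first assertion follows.

Let $\pi'\subset\pi$, with $\pi\in\mc A$ and $\pi'$ of finite length in the block. After passing to a quotient of $\pi$, we may assume that the inclusion is essential. Some $z^m-1$ kills $\pi'$, and is then nilpotent on the Noetherian object $\pi$. Enlarging $m$, we may assume that $z^m=1$ on $\pi$. Write $G/z^{m\mb Z}=K_0*_{K_{01}}K_1$, where $K_0$ and $K_1$ are the stabilizers of a vertex of the tree and of an edge containing it. These groups are profinite.

Given a finite $K_0$-submodule $W_0\subset\pi$ containing a $K_1$-submodule $W_1$, let $\pi_W$ be the universal representation receiving compatible maps from $W_0$ and $W_1$. Then $\pi=\varinjlim\pi_W$. As $\pi$ is Noetherian, $\pi_W\to\pi$ has a section for some $W$. Enlarging $W$, we may assume that $W_0$ contains the pro-$p$ Iwahori invariants of $\pi'$, and that the section is the tautological map on them.

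Choose $n$ with $\varpi^n\pi=0$. Embed $W_i$ in a finite sum $\Omega_i$ of copies of $C^\infty(K_i,\OO/\varpi^n)$, with multiplicities chosen so that $\Omega_0\cong\Omega_1$ over $K_{01}$. This gives two embeddings $f,g$ of $W_1$ in one injective representation $\Omega$ of $K_{01}$ over $\OO/\varpi^n$. By injectivity, elementary automorphisms of $\Omega^2$ carry $(f,0)$ to $(f,g)$ and then to $(0,g)$. So $\Omega_0^2$ and $\Omega_1^2$ glue to an admissible representation of $G$, receiving a map from $\pi_W$ that is injective on $W_0$. (Such gluing goes back to Pa\v sk\=unas; compare \cite{EP}.) The resulting map from $\pi$ is injective on $\pi'$. Its image is finitely generated and admissible, so it has finite length \cite[I, Thm.~2.3.8]{Ord}. Project this image to the block.
\end{proof}

Fix $\rb$, and let $\mf C$ be the category of Pontryagin duals of locally finite representations in its block, with no central character imposed. Let $P=P_0\oplus P_1$ be a projective generator that is a finite sum of projective envelopes of simple objects. Here $P_0$ accounts for the infinite-dimensional irreducibles and $P_1$ for the characters. Put $\Lambda=\End(P)$, and let $e$ be the projector onto $P_0$. The action of $Z$ on smooth representations makes $\Lambda$ a $C$-algebra.

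The functor $\Hom(P,-)$ identifies $\mf C$ with compact right $\Lambda$-modules. For $\pi\in\mc A$ put
\[
\wh\pi=(P\otimes_\OO\pi)_G=\Hom_G(\pi,P^\vee)^\vee.
\]
The two expressions agree on compact inductions, because $K$ is topologically finitely generated, and both are right exact. This functor identifies finite length representations in the block with finite left $\Lambda$-modules. In general, $\wh\pi$ is the limit of the system $\pi^\wedge$ of Lemma \ref{AR}. So $\pi\mapsto\wh\pi$ is exact. The module $\wh\pi$ is finitely generated, because its cosocle is finite.

\subsection{Colmez's construction with coefficients}

Let $A$ be a Noetherian $\OO$-algebra with $p^r=0$. Let $D$ be a finitely generated \'etale $(\varphi,\Gamma)$-module over $A((X))$, and let $\delta:\Qp^\times\to A^\times$ be locally constant. The monoid $P^+$ of matrices $\sm{p^nu}b01$, with $n\ge0$, $u\in\Zp^\times$ and $b\in\Zp$, acts on $D$ by $(1+X)^b\varphi^n\sigma_u$. We also have the left inverse $\psi$ of $\varphi$ and the projectors $\Res_U$ for compact open $U\subset\Zp$.

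A \emph{lattice} is a finitely generated $A[[X]]$-submodule that spans $D$. Lattices define the topology and the bounded subsets. Fix a $\Gamma$-stable lattice $M$, and put $M_n=X^{np^{r-1}}M$. Since $\varphi(X^{p^{r-1}})=X^{p^r}$, there is a $c$ with $\varphi(M_n)\subset M_{pn-c}$ and $\psi(M_n)\subset M_{\lfloor n/p\rfloor-c}$. Hence there is an $h$ such that
\begin{equation}\label{contract}
\varphi(M_n)\subset M_{n+1},\qquad\psi(M_{-n-1})\subset M_{-n}\qquad(n\ge h).
\end{equation}

Following \cite[\S II.1]{Col}, for $x\in\Res_{\Zp^\times}D$ put
\[
w_\delta(x)=\lim_n\sum_{j\in\Zp^\times\bmod p^n}\delta(j)\,g_j\Res_{j+p^n\Zp}x,\qquad g_j=\sm{-j^{-2}}{2j^{-1}}01.
\]
Colmez's estimate shows that this converges uniformly on lattices. Indeed, let $j'\equiv j\bmod p^{n-1}$ and $g=\sm{p^n}{j'}01$. Then $g_jg=g_{j'}g\gamma$ with $\gamma\equiv1\bmod p^{n-2}$. For $x$ in a fixed lattice and $n$ large, $\Res_{j'+p^n\Zp}x=gy$ with $y\in M_{-h}$. Also $\delta(j)=\delta(j')$, and $(\gamma-1)y\in M_h$ by continuity. So consecutive sums differ by an element of $M_{h+n}$. Thus $w_\delta$ is continuous, $A$-linear and natural in $(A,D,\delta)$. Set
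\[
D\boxtimes_\delta\mathbf P^1=\{(x_1,x_2)\in D^2:\Res_{\Zp^\times}x_2=w_\delta\Res_{\Zp^\times}x_1\}.
\]

Colmez gives formulas for the action of a set of generators of $G$, as finite expressions in $P^+$, $\psi$, $\delta$ and $w_\delta$. These operators are therefore also continuous, $A$-linear and natural. We need the following features of them.
\begin{itemize}
\item The centre acts by $\delta$, and $w$ interchanges $x_1$ and $x_2$.
\item The map $x\mapsto(x,w_\delta\Res_{\Zp^\times}x)$ embeds $D$ equivariantly for $P^+$, and $D\boxtimes_\delta\mathbf P^1=D\oplus w\varphi(D)$.
\item The element $\sm p001$ replaces $x_2$ by $\delta(p)\psi(x_2)$, and $\sm1p01$ replaces $x_1$ by $(1+X)^px_1$.
\end{itemize}
Put $\mb D=(D\boxtimes_\delta\mathbf P^1)\otimes(\delta^{-1}\circ\det)$. Call $(D,\delta)$ \emph{compatible} if the formulas define an action of $G$, continuous when $A$ is finite, and $\mb D$ has a bounded open $G$-stable submodule.

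\begin{lemma}\label{L}
\begin{enumerate}
\item If the formulas define an action, then the $A[G]$-span $L$ of $M_h$ is the smallest open $G$-stable submodule of $\mb D$.
\item If $L$ is bounded, then $L\subset M_{-h}\times M_{-h}$.
\item Over finite rings, compatible pairs are closed under finite sums and subquotients. For such pairs, $L$ has no nonzero finite subrepresentations or continuous finite quotients, and the functor $L$ is exact up to finite modules.
\end{enumerate}
\end{lemma}

\begin{proof}
The module $L$ contains the open set $M_h+wM_h$. Any open stable submodule contains $\varphi^n(M_h)$ for large $n$, and hence contains $M_h$. This proves (1). The two projections of $L$ to $D$ are equal, and $\psi$ is surjective on them, so \eqref{contract} gives (2).

In (3), the functor $\mb D$ is exact, and compact open submodules are commensurable. This gives the assertions about subquotients and exactness. Minimality excludes finite quotients. A finite subrepresentation is fixed by $\SL_2(\Qp)$, so its coordinates are killed by the unit $(1+X)^p-1$.
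\end{proof}

\subsection{The Montr\'eal functor}

Let $\vc$ be the Montr\'eal functor on duals of representations with central character, normalized as in \cite{PT}. We use two results, both valid for all $p$.

\begin{enumerate}
\item[(M1)] Let $\pi$ have finite length and central character $\zeta$, and let $D$ be the $(\varphi,\Gamma)$-module of $\vc(\pi^\vee)$. The formulas for $(D,\zeta)$ define a continuous action, and there is a natural continuous $G$-map $\pi^\vee\to\mb D$ with finite kernel and open image. For characters with values in $\OO/\varpi^n$, the functor $\vc$ sends the dual of $\Ind_B^G(\theta_2\otimes\theta_1\varepsilon^{-1})$ to $\theta_2$. See \cite[\S\S II.1, IV.4]{Col} and \cite[\S III]{CD}.
\item[(M2)] The functor $\vc$ identifies the finite length objects of $\mf C$ dual to representations with central character $\zeta$, modulo the finite ones, with finite $E_\zeta$-modules \cite[Thm.~1.4 and \S1.1]{PT}.
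\end{enumerate}

A finite $E$-module $V$ has a $(\varphi,\Gamma)$-module, and a character $\delta$ given by the action of $C$.

\begin{proposition}\label{montreal}
The pair attached to a finite $E$-module $V$ is compatible, and $L(V)$ is a finite length object of $\mf C$. We can choose $P_0$ so that $e\Lambda e=E^{op}$ as $C$-algebras and $\Hom(P_0,L(V))=V$ naturally in $V$.
\end{proposition}

\begin{proof}
The ring $E$ embeds in $M_2(R^\square_{\rb})$, and $R^\square_{\rb}$ is reduced and $\OO$-flat. So $E$ acts faithfully on the product of all lifts $V_y$ of $\rb$ to rings of integers of $p$-adic fields. By compactness, $V$ is a subquotient of a finite sum of modules $V_y/p^n$. Each of these is compatible by (M2) and (M1), so $V$ is too. For simple $V$, (M1) shows that $L(V)$ has finite length and lies in $\mf C$. Lemma \ref{L}(3) extends this to all $V$.

The functor $\Psi(V)=\Hom(P_0,L(V))$ is exact and $C$-linear. So it is given by tensoring with the compact bimodule $N=\varprojlim\Psi(E/\m^n)$, which is flat over $E$ and hence over $C$. Choose $\zeta:C\to\OO$, with kernel $\mf p$. By (M1), (M2) and Proposition \ref{E}, $\Psi$ is an equivalence on modules killed by $\mf p$. Thus $N/\mf pN$ is a finitely generated projective generator over $e\Lambda e/\mf p$, with endomorphism ring $(E/\mf p)^{op}$.

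Lift it to a projective module $N'$ with a map $N'\to N$. By flatness of $N$ and Nakayama's lemma, this map is an isomorphism. Then $\End(N)$ is $C$-flat, being a summand of a finite sum of copies of $N$. The same argument shows that $E^{op}\to\End(N)$ is an isomorphism. Now replace $P_0$ by $N\otimes_{e\Lambda e}P_0$.
\end{proof}

We fix this choice. Then $\Hom(P_0,-)$ agrees with $\vc$ on objects with central character. Lemma \ref{L}(3) gives the following description of $L$.

\begin{corollary}\label{intermediate}
Let $N$ be a finite right $\Lambda$-module generated by $V=Ne$. Then $\Hom(P,L(V))$ is naturally the image of $N$ in $\Hom_{e\Lambda e}(\Lambda e,V)$.
\end{corollary}

\begin{proof}
The module $\Hom(P,L(V))$ has no nonzero submodule or quotient killed by $e$. So it is the submodule of $\Hom_{e\Lambda e}(\Lambda e,V)$ generated by $V$.
\end{proof}

\section{The $p$-adic local Langlands embedding}\label{s5}

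\subsection{The embedding for a block}

For a finitely generated projective left $\Lambda$-module $Q$, let $\Phi(Q)$ be the quotient of $eQ\otimes_E\cV$ by its largest subsheaf with nowhere dense support. Put $\cT=\Phi(\Lambda)$. This is a coherent sheaf of right $\Lambda$-modules on $\fX$, generated by $\cT e=\cV$, and $\Phi(Q)=\cT\otimes_\Lambda Q$. If the block contains no character, then $e=1$ and $\cT=\cV$.

\begin{theorem}\label{block}
We have $\End(\cT)=\Lambda^{op}$, and $\cT$ has flat dimension at most $1$ over $\Lambda$. Both $\Lambda$ and $\cT$ are flat over $C$. The functor $\cT\otimes^L_\Lambda-$ embeds the bounded derived category of finitely generated $\Lambda$-modules fully faithfully into $D^b_{coh}(\fX)$. The same holds after base change along any $\zeta:C\to\OO$.
\end{theorem}

\begin{proof}
If $\rb$ is irreducible, then $\Lambda^{op}=E=M_2(R)$, and this is Morita theory. So let $\rb$ be reducible.

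\emph{The universal principal series.} Let $\Pi$ be the limit of the left $\Lambda$-modules attached to $\Ind_B^G(\theta_2\otimes\theta_1\varepsilon^{-1})$ over the finite quotients of $\Theta$. It is flat over $\Theta$, and $e\Pi$ is free of rank one. By (M1), $E$ acts on $e\Pi$ through $\theta_2$ at every $\OO$-point of $\Theta$. These points are dense, so $e\Pi\cong E/J$.

Let $\Ord$ be the right adjoint of $\Ind_B^G$ on locally admissible representations. By adjunction, $\Ext^i_\Lambda(\Pi,\wh\pi)=R^i\Ord(\pi)$ for $\pi$ of finite length in the block. By \cite[II, \S3.6]{Ord} and \cite{EP}, these groups are finite and vanish for $i\ge2$. Moreover $R^1\Ord$ is a fixed twist of the Jacquet functor for $\bar B$.

A principal series has no nonzero finite quotient, so a generator of $e\Pi$ generates $\Pi$. We obtain an exact sequence
\[
0\to Q_1\to Q_0=\Lambda e\to\Pi\to0
\]
in which $Q_1$ is finitely generated projective and $eQ_1=J$. A character has nonzero Jacquet module, so each character in the block is a quotient of $Q_1$. Hence $Q_0\oplus Q_1$ is a projective generator.

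The kernel of $J\otimes_E\cV\to J\cV$ is $\Tor_1^E(\Theta,\cV)$, which is supported on the reducible locus $q(\mb B)$. This locus is nowhere dense, since $\mb B$ has codimension $1+\nu$ in $\mb P$. As $\fX$ is Cohen--Macaulay, Lemma \ref{W} gives $\Phi(Q_1)=\cW$. Thus $\cT$ is additively equivalent to $\cV\oplus\cW$, and
\begin{equation}\label{eis}
\cT\otimes^L_\Lambda\Pi=\cE,
\end{equation}
compatibly with the actions of $\Theta=E/J$.

\emph{The endomorphism ring.} Let $Q$ be $Q_0$ or $Q_1$. We must show that $u:Q\to Q'=\Hom(\cT,\Phi(Q))$ is bijective. By Lemma \ref{W}(1), $eu$ is bijective. By Proposition \ref{weights}, $\Hom(\Pi,Q')=\Hom(\cE,\Phi(Q))=0$, and so $\Hom(\Pi,Q)=0$ too. Consider
\begin{equation}\label{compare}
\Ext^1(\Pi,Q)\to\Ext^1(\Pi,Q')=\Ext^1(\cE,\Phi(Q)).
\end{equation}
The source is finitely generated projective over $\Theta$. Indeed, the Jacquet functor is left adjoint to $\Ind_{\bar B}^G$, which is exact and preserves finite length. The target is maximal Cohen--Macaulay by Proposition \ref{weights}.

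The kernel and cokernel of $u$ are modules over $\Lambda/\Lambda e\Lambda$. This ring is profinite, since $e\Lambda$ is finitely generated over $E$. Its finite modules correspond to representations trivial on $\SL_2(\Qp)$. So $T\cap\SL_2(\Qp)$ acts on $\Ext^1(\Pi,\Lambda/\Lambda e\Lambda)$ by one fixed character. By right exactness, the same holds with any $\Lambda/\Lambda e\Lambda$-module as second argument. It follows that \eqref{compare} is an isomorphism outside a locus on which $\theta_1/\theta_2$ is fixed. That locus has codimension $2$ in $\Spec\Theta$. Both modules are maximal Cohen--Macaulay, so \eqref{compare} is an isomorphism. The five lemma now shows that $\Hom(Q_1,u)$ is bijective, and hence so is $u$.

Thus $\Lambda^{op}=\End(\cT)$ is module-finite over $R$, and Proposition \ref{flat} bounds the flat dimension. The sheaf $\cT$ is $C$-flat by Lemma \ref{W}(2). Each $\Hom(Q_i,Q_j)$ is built from $E$, $J$ and projective $\Theta$-modules, so $\Lambda$ is $C$-flat.

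\emph{Full faithfulness.} Let $N$ be finitely generated, and put $\cF=\cT\otimes^L_\Lambda N$. By Lemma \ref{proj}, $Y_n(\cF)=Y_n(\cT)\otimes^L_\Lambda N$, which vanishes for $n<0$. By Lemma \ref{Y}, the formula in Lemma \ref{proj}(2) therefore holds with $\cE$ in place of $\mc P$. It holds for $\cV$, so it holds for $\cW$ and $\cT$. Hence $\RHom(\cT,\cT\otimes^L_\Lambda N)=N$. Resolving the first variable by free modules gives full faithfulness. By $C$-flatness and adjunction, the same identity proves the assertion after base change along $\zeta$.
\end{proof}

Let $\cT_S$ and $\cV_S$ be the stalks at $\rb$, and put $I=\mc IS$.

\begin{proposition}\label{support}
\begin{enumerate}
\item If $\pi$ is compactly induced from a finite representation of $K$ or $KZ$, then $\Tor_1^\Lambda(\cT,\wh\pi)=0$.
\item For every $\pi\in\mc A$, the $S$-module $\cT_S\otimes_\Lambda\wh\pi$ is killed by a power of $I$.
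\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $\pi$ is induced from a Serre weight $\sigma$, and in (2) that it is induced from $K$.

Suppose that $\rb$ is reducible. The module $\wh\pi$ is the limit of the $(\pi/\mf a\pi)^{\wh{\ }}$ over ideals $\mf a$ of finite index in the Hecke algebra. The operator $t$ is invertible on it, since the block has no supersingular member. If $\dim\sigma>1$, then \eqref{BL} gives $\wh\pi=\Pi\otimes_\Theta\Theta'$. Here $\Theta'$ is a product of at most two power series rings over $k$. They parametrize unramified twists of the two residual characters, with fixed product in the case of $KZ$. So \eqref{eis} and Lemma \ref{W}(3) give (1). If $\dim\sigma=1$, then $\wh\pi$ embeds in such a module, and (1) follows from the bound on flat dimension.

In either case the kernel of $R\to\Theta'$ kills $\wh\pi$. Let $S\to A=k'[[u]]$ be a local map whose kernel lies in the support of $\cT_S\otimes_\Lambda\wh\pi$. After a finite extension of $A$, the pseudorepresentation of $\cV_A$ is the sum of unramified twists of $\chi_1$ and $\chi_2$. So $\cV_A$ is an extension of these characters in some order. All the $\cV_A/u^n$ are then points of a stack $\mc Y$, and by Lemma \ref{ext} they lie in a single $\cX_m$. Thus $IA=0$. Such maps detect nilpotence on the support, which proves (2).

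Suppose that $\rb$ is irreducible. Then $\cT$ is flat over $\Lambda$, which gives (1). Lift $\sigma$ to an algebraic representation $\sigma^\circ$ over $\OO$, and put
\[
N=\varprojlim_n\cT_S\otimes_\Lambda(\ind_K^G\sigma^\circ/\varpi^n)^{\wh{\ }}.
\]
This is a finitely generated $\OO$-flat $S$-module lifting $\cT_S\otimes_\Lambda\wh\pi$. So points $y$ with values in $p$-adic fields are dense in its support. At such a point, the Banach representation dual to $\varprojlim L(V_y/p^n)$ contains $\sigma^\circ[1/p]$. It has irreducible supersingular reduction, and its Galois representation is $V_y[1/p]$. The description of locally algebraic vectors by the classical local Langlands correspondence \cite[Thm.~1.3]{CDP} shows that $V_y[1/p]$ is crystalline, with Hodge--Tate weights determined by $\sigma^\circ$. By (X5), $N/\varpi$ is supported on $V(I)$.
\end{proof}

\subsection{Construction of the functor}

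Let $A$ be of finite type over some $\OO/\varpi^n$, and let $D\in\cX(A)$, with its character $\delta$. We write $\mb D_A$ and $L_A$ for the resulting objects.

\begin{proposition}\label{families}
The pair $(D,\delta)$ is compatible. For $\pi\in\mc A$, the module $F_A(\pi)=(L_A\otimes_\OO\pi)_G$ is finitely generated over $A$. If $A'$ is an $A$-algebra of finite type, the map $F_A(\pi)\otimes_AA'\to F_{A'}(\pi)$ is surjective, and it is bijective if $A'$ is flat. For a maximal ideal $\mf n$ of $A$,
\[
F_A(\pi)\otimes_A\wh A_{\mf n}=\varprojlim_jF_{A/\mf n^j}(\pi).
\]
\end{proposition}

\begin{proof}
The module $\mb D_A$ embeds in $\prod_{\mf n,j}\mb D_{A/\mf n^j}$. So Proposition \ref{montreal} shows that the formulas define an action. Realize $D$ as a summand of $A((X))^m$ in such a way that $M_{-h}\subset A[[X]]^m$. By Lemma \ref{L}(2) over $A/\mf n^j$, the negative Laurent coefficients of the coordinates of an element of $L_A$ lie in every $\mf n^j$. So they vanish, and $L_A$ is bounded.

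For an open normal subgroup $K'\subset K$ and large $n$, the submodule $\sum_{g\in K'}(g-1)L_A$ contains $\varphi^n(X)M_h+w\varphi^n(X)M_h$. It is therefore open. This shows that $F_A(\pi)$ is finitely generated, and that every invariant pairing on $L_A\times\pi$ with discrete values is continuous in $L_A$.

By Lemma \ref{L}(1), $L_{A'}$ is the closure of the image of $L_A\otimes_AA'$. This gives surjectivity. If $A'$ is flat, that closure is $\varprojlim_W(L_A/W)\otimes_AA'$, where $W$ runs over open submodules. Invariant pairings then extend uniquely, giving bijectivity.

Similarly, the profinite module $\wh L=\varprojlim_W(L_A/W)\otimes_A\wh A_{\mf n}$ embeds in $\mb D_{\wh A_{\mf n}}$, and hence in $\prod_j\mb D_{A/\mf n^j}$. It surjects onto each $L_{A/\mf n^j}$, so compactness gives $\wh L=\varprojlim L_{A/\mf n^j}$. Both sides of the last formula are now Pontryagin dual to $\Hom_G(\pi,\wh L^\vee)$.
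\end{proof}

By smooth descent we obtain a coherent sheaf $F_{\cX'}(\pi)$ on each closed substack $\cX'$ of some $\cX_n$. Inclusions of substacks give surjections of these sheaves.

Fix $\rb$. Generators of the $E$-module $\Hom(\cT,\cV)=\Lambda e$ give a map $\cT\to\cV^m$, which is injective because $\cW\subset\cV$. If $\mf a\subset S$ is the ideal of $\cX'$, then Corollary \ref{intermediate} and Proposition \ref{families} compute the stalk:
\begin{equation}\label{stalk}
F_{\cX'}(\pi)_S=\bigl(\cT_S/(\cT_S\cap\mf a\cV_S^m)\bigr)\otimes_\Lambda\wh\pi.
\end{equation}

\begin{proposition}\label{F}
There is a right exact functor $F:\mc A\to\Coh(\cX)$, sending $\mc A_\zeta$ to $\Coh(\cX_\zeta)$, with the following property. For every $\rb$, the completion of $F(\pi)$ along $\mc Z_{\rb}$ is naturally isomorphic to the $\m$-adic completion of $\cT\otimes_\Lambda\wh\pi$, as a pro-object.
\end{proposition}

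\begin{proof}
By Artin--Rees, there is an $n_0$ with $\cT_S\cap I^{n+n_0}\cV_S^m\subset I^n\cT_S$ for all $n$. We can choose $n_0$ independently of $\rb$. Indeed, $n_0=0$ works unless the block contains a character, and there are only finitely many such blocks up to unramified twist.

Put $F_n=F_{\cX_{n+n_0}}(\pi)/\mc I^n$. By \eqref{stalk}, its stalks are $(\cT_S\otimes_\Lambda\wh\pi)/I^n$. Hence $F_{n+1}/\mc I^n=F_n$. The supports of the sheaves $\mc I^nF_{n+1}$ form a decreasing sequence of closed sets. By Proposition \ref{support}(2), no closed point lies in all of them. So they are eventually empty, and $F_n$ is eventually constant.

Define $F(\pi)$ to be this constant value. Its stalks are $\cT_S\otimes_\Lambda\wh\pi$, so $F$ is right exact. Since $Z$ acts on $\mb D$ by $\delta^{-1}$, the functor sends $\mc A_\zeta$ to $\Coh(\cX_\zeta)$.

For the last assertion, we construct natural maps
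\begin{equation}\label{roof}
F(\pi)|_{\fX_j}\longrightarrow F_{\fX_j}(\pi)\longleftarrow(\cT\otimes_\Lambda\wh\pi)|_{\fX_j}.
\end{equation}
The first is the transition map. For the second, let $\Spec A$ be a chart of $\fX_j$. Then $\cT_A$ is the union of the finite modules $V\Lambda$, where $V$ runs over finite $E$-submodules of $\cV_A$. Corollary \ref{intermediate} gives maps $V\Lambda\otimes_\Lambda P\to L(V)\to\mb D_A$, which land in $L_A$ by minimality of $L(V)$. By naturality they assemble to an $A[G]$-linear map $\cT_A\otimes_\Lambda P\to L_A$, compatible with change of chart. Tensor with $\pi$ and take coinvariants.

On the stalk at $\rb$, both maps in \eqref{roof} are the quotient map to \eqref{stalk} with $\mf a=\m^jS$. By Artin--Rees, they are surjective with pro-zero kernels. This can be checked on that one stalk, so both are isomorphisms of pro-objects.
\end{proof}

Let $\mc P\subset\mc A$ consist of the $\pi$ with $\Tor_1^\Lambda(\cT,\wh\pi)=0$ for every block. It is closed under extensions and, by Theorem \ref{block}, under subobjects. It contains the compact inductions by Proposition \ref{support}(1). So every object of $\mc A$ has a two-term resolution in $\mc P$, and $D^b(\mc P)=D^b(\mc A)$. The functor $F$ is exact on $\mc P$, as one sees on stalks. We define $\mf A$ to be the induced functor on $D^b(\mc A)$, and we define $\mf A_\zeta$ in the same way from $\mc P\cap\mc A_\zeta$. These functors have all the properties stated in Theorem \ref{main}, except perhaps full faithfulness.

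\subsection{Full faithfulness}

\begin{proof}[Proof of Theorem \ref{main}]
We treat the two functors together, writing $\mf A$ for either. Let $\Delta(\pi,\pi')$ be the cone of
\[
\RHom(\pi,\pi')\to\RHom(\mf A\pi,\mf A\pi').
\]
We must show that it vanishes. Since $\mf A$ has bounded amplitude, we may resolve $\pi$ on the left and assume that $\pi=\ind\tau$. Here $\tau$ is a finite representation of $K$, or of $KZ$ when $\zeta$ is fixed.

\emph{Step 1: $\pi'$ has finite length.} We may assume that $\pi'$ lies in the block of $\rb$. The stalks of $\mf A\pi'$ at all other closed points vanish, so by (X2) it is supported on $\mc Z_{\rb}$. Apply Lemma \ref{AR} to sheaves on $\cX$ and on $\fX$. Together with Lemma \ref{completion} and Proposition \ref{F}, it gives
\[
\Ext^i_{\cX}(\mf A\pi,\mf A\pi')=\Ext^i_{\fX}(\cT\otimes^L_\Lambda\wh\pi,\cT\otimes^L_\Lambda\wh{\pi'}).
\]
By Theorem \ref{block}, this is $\Ext^i_\Lambda(\wh\pi,\wh{\pi'})$. By Lemmas \ref{AR} and \ref{repAR}, that is $\Ext^i(\pi,\pi')$. These identifications are induced by functors that commute up to natural isomorphism, so $\Delta(\pi,\pi')=0$. The same argument applies with $\zeta$ fixed.

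\emph{Step 2: $\pi'=\ind_{KZ}^G\sigma$ for a Serre weight $\sigma$.} By Step 1 and \S\ref{blocks}, we may assume that $\dim\sigma>1$. Every nonzero element of $k[t]$ is injective on $\pi'$ with cokernel of finite length. So Step 1 shows that the $H^i(\Delta(\pi,\pi'))$ are vector spaces over $k(t)$. It now suffices to find $f\ne0$ such that the $\Ext$ groups on both sides become finitely generated over $A=k[t,1/f]$ after inverting $f$. Indeed, a $k(t)$-vector space that is finitely generated over $A$ is zero.

On the representation side, take $f$ divisible by $t$. By \eqref{BL}, the restriction of $\pi'[1/f]$ to $KZ$ is the tensor product of $A$ with an admissible representation. Frobenius reciprocity gives the required finiteness.

On the Galois side, regard $F(\pi')$, with its endomorphism $t$, as a coherent sheaf on $\cX_n\times\mb A^1$ for some $n$. A finite type point $(\rho,\lambda)$ lies in its support only if $\rho$ lies in the support of $F(\pi'/(t-\lambda))$. For $\lambda\ne0$, this forces $\rho^{ss}=\chi_1\mathrm{ur}_\lambda\oplus\chi_2\mathrm{ur}_\lambda^{-1}$, with $\chi_1,\chi_2$ depending only on $\sigma$. Choose $f$ to remove also the finitely many $\lambda$ at which the ratio of these characters is $1$ or $\omega^{\pm1}$.

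By Lemma \ref{ext}, the support over $\Spec A$ then lies in the union of two closed substacks of the form $[\Spec A[b]/\Gm^2]$, with $b$ of nonzero weight. A coherent sheaf supported on this union has a finite filtration by sheaves on one or the other substack. Its cohomology is therefore finitely generated over $A$.

Finally, consider the local $\Ext$ sheaves $\varinjlim_m\underline{\Ext}^j_{\cX_m}(F(\pi),F(\pi'))$. By Lemma \ref{AR}, on a smooth chart $\operatorname{Spf}A'$ they are given by $\Ext^j_{A'}$, and $A'$ is Noetherian. So they are coherent sheaves on $\cX_n$. As sheaves on $\cX_n\times\mb A^1$, they are supported within the support of $F(\pi')$. The local-to-global spectral sequence now gives the required finiteness.

When $\zeta$ is fixed, every object has a finite filtration by quotients of representations $\ind_{KZ}^G\sigma$. So Steps 1 and 2 finish that case. For the rest of the proof no central character is fixed.

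\emph{Step 3: $\pi'=\ind_K^G\sigma$.} By Step 2, $z-1$ acts invertibly on $\Delta(\pi,\pi')$. The group $\Gm$ acts on each $\cX_n$ by unramified twists. Twisting $D$ by $\mathrm{ur}_u$ twists $\mb D$ and $L$ by $\mathrm{ur}_u^{-1}\circ\det$, which is trivial on $K$. So $F(\pi)$ and $F(\pi')$ are $\Gm$-equivariant, and the $\Ext$ groups between them are $\mb Z$-graded.

The groups $\Ext^i_G(\pi,\pi')=\Ext^i_K(\tau,\pi')$ are also graded, by the valuation of the determinant on the support. The comparison map commutes with twisting by every $u\in\bar k^\times$, so it respects the gradings. The element $z$ is homogeneous of nonzero degree. Hence the kernels and cokernels are graded $k[z^{\pm1}]$-modules, and so they are free. Each $H^i(\Delta(\pi,\pi'))$ is therefore a free $k[z^{\pm1}]$-module on which $z-1$ is invertible, so it is zero.

\emph{Step 4: $\pi'$ is arbitrary.} By Step 3, $\Delta(\pi,-)$ vanishes on inductions of finite representations of compact open subgroups, since these subgroups are conjugate into $K$. The cellular chain complex of the extended building, tensored with $\pi'$, is a resolution of $\pi'$ of length two. It is a filtered union of subcomplexes whose terms are finite sums of such inductions. The category $\Mod_G^{sm}(\OO)$ is locally Noetherian, so $\RHom(\pi',-)$ commutes with this union. Thus $\pi'$ is a summand, in the derived category, of one of the subcomplexes, and $\Delta(\pi,\pi')=0$.
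\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Ind-completion gives a fully faithful functor $\Ind D^b(\mc A)\to\IndCoh(\cX)$. As $\Mod_G^{sm}(\OO)$ is locally Noetherian, the source is the homotopy category of complexes of injectives \cite{Kra}. The unbounded derived category embeds in it as the K-injective complexes. The same argument applies with $\zeta$ fixed.
\end{proof}

The functor on $\Ind D^b(\mc A)$ preserves colimits. We do not assert this for its restriction to the unbounded derived category.

\begin{remark}\label{recover}
By Step 1, $\mf A_\zeta$ sends finite length representations in the block of $\rb$ to complexes supported on $\mc Z_{\rb}$. By Lemmas \ref{AR} and \ref{completion}, these may be regarded as complexes with $\m$-power torsion cohomology on any algebraic model of the stack of Galois representations. The stack used in \cite{JNW} also includes a trivialization of $\wedge^2\cV$. Pullback along this $\Gm$-torsor is fully faithful on complexes of scalar weight $1$. Arguing as for Corollary \ref{cor}, we recover the statement of \cite[Thm.~1.1.1]{JNW}, for every $p$.
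\end{remark}

\end{document}
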